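# Siegel series on unitary loop groups and $L$-functions of hyperelliptic curves

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

Let $G$ be a reductive group over a global field $F$, let $P^-$ be a parabolic subgroup, and let $U$ be the unipotent radical of an opposite one. An Eisenstein series induced from a character of $P^-$ has Fourier coefficients along $U$, and the big cell contributes an Euler product to each of them. The local factors are called *Siegel series*. For $Sp(2n)$ and $U(n,n)$ they have the form
$$b_\pi(T;s)=\int \nu(R)^{-s}\psi(\operatorname{tr}TR)\,dR,$$
where $R$ runs over symmetric or hermitian matrices and $\nu(R)$ measures the denominator of $R$.

Siegel series interpolate local densities. They also show how an Eisenstein series built from abelian data can produce $L$-functions which vary with the index $T$. For symmetric $T$ of even size one meets the quadratic character attached to $\det T$ (cf. [Shi]). Y. Hironaka [Hi] wrote the hermitian Siegel series as an integral over the solutions of a quadratic matrix equation, and deduced its $L$-factors and functional equation from spherical functions. On $G_2$, D. Jiang and S. Rallis [JR] found $\zeta_K/\zeta_F$ for cubic algebras $K$ (see also [Xi]). All of these are Artin $L$-functions, while the $L$-functions of the Langlands–Shahidi method belong to cusp forms which are supplied at the outset. One may ask whether an Eisenstein series can produce, by itself, the $L$-function of a variety of positive dimension which is not known to be automorphic.

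Eisenstein series on loop groups were introduced by H. Garland [Ga1] and M. Kapranov [Ka]. To extend the Langlands–Shahidi method to them, A. Braverman and D. Kazhdan proposed the *negative* series, induced from a parabolic subgroup opposite to the standard ones ([BK], [Ga2], [GMP]). The local integrals have been computed for the trivial character ([BFK], [BGKP]) and, by M. Patnaik [Pa], for Whittaker characters. In both cases the answer is given by root data.

In this paper we answer the question affirmatively for all elliptic and hyperelliptic curves. We take for $G$ the unitary group of a symmetric matrix $S$ of size $2m$ over $F((z^{-1}))$, with the involution $z\mapsto -z$. The Fourier coefficients of the negative Eisenstein series are indexed by self-adjoint matrices $T$. When $T$ has distinct eigenvalues, we prove that the $T$-th coefficient is
$$\frac{\Delta(t)}{L(t+1,C)\,L(3t+1,C)\,L(5t+1,C)\cdots},\qquad t=s-m,$$
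where $C$ is the curve of genus $m-1$
$$y^2=(-1)^m\det S\cdot\det(\lambda-T),$$
and $\Delta(t)$ is an explicit product of Hecke $L$-functions independent of $T$. Finitely many places are omitted from the Euler products. To our knowledge, this is the first appearance of Hasse–Weil $L$-functions of curves of arbitrary genus in Fourier coefficients of Eisenstein series.

In §1 we define the Siegel series $b_\pi(T;s)$ of the loop group and prove an equidistribution lemma for hermitian lattices. In §2 we express $b_\pi(T;s)$ as a limit of finite-dimensional integrals over the solutions of a quadratic matrix equation (Theorem 2.1). In §3 we evaluate this limit, for every integral $T$, by Gauss sums on finite modules (Theorem 3.1). In §4 we obtain the product formula (Theorem 4.1).

In §5 we pass to global fields (Theorem 5.1) and show that every elliptic or hyperelliptic curve occurs. We also show that continuation of the Fourier coefficient to $\operatorname{Re}s>m$ is equivalent to continuation of $L(s,C)$ up to its critical line. We do not prove this continuation over number fields in general, and we claim no new case of the Hasse–Weil conjecture.

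## 1. Siegel series $b_\pi(T;s)$ on the unitary loop group

Until §5, $k$ is a non-archimedean local field with ring of integers $\mathcal O$, prime element $\pi$, and residue field $\mathbb F$ of odd cardinality $q$. A bar denotes reduction modulo $\pi$, and $\ell$ denotes length. We fix an additive character $\psi$ of conductor $\mathcal O$, and put $\bar\psi(a)=\psi(a/\pi)$ for $a\in\mathbb F$. We write $\chi$ for the quadratic character of $\mathbb F^\times$, with $\chi(0)=0$.

Let $N=2m\ge2$, let $S\in GL_N(\mathcal O)$ be symmetric, and let $T\in M_N(\mathcal O)$ be *self-adjoint*, that is, $ST$ is symmetric. We set
$$f(\lambda)=(-1)^m\det S\cdot\det(\lambda-T),\qquad \epsilon=\chi((-1)^m\det S),\qquad Y=q^{m-s},$$
$$\gamma_n=\prod_{1\le j\le n}(1-q^{-j}),\qquad \sigma_n=\prod_{1\le j\le n,\ j\text{ odd}}(1-q^{-j}).$$
Thus $\gamma_n$ and $\sigma_n$ are the proportions of nonsingular matrices in $M_n(\mathbb F)$ and $\mathrm{Sym}_n(\mathbb F)$.

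**1.1.** For $A=k$, $\mathcal O$ or $\mathbb F$, put
$$\mathcal H_A=A((z^{-1}))^N=\mathcal H_A^+\oplus\mathcal H_A^-,\qquad \mathcal H_A^+=A[z]^N,\quad \mathcal H_A^-=z^{-1}A[[z^{-1}]]^N.$$
We omit the subscript when $A=\mathcal O$. The form $h(y,y')={}^ty(-z)\,S\,y'(z)$ is hermitian, and its coefficient of $z^{-1}$ is an alternating form $\langle y,y'\rangle$. With $g^*(z)=S^{-1}\,{}^tg(-z)\,S$, define
$$G(A)=\{g\in GL_N(A((z^{-1})))\mid g^*g=1\},\qquad P^-(A)=G(A)\cap GL_N(A[z]),$$
$$U(A)=\{u\in G(A)\mid u=1+u_1z^{-1}+u_2z^{-2}+\cdots\}.$$
For $N\ge4$, the elements of determinant $1$ in $G$ form a loop group of type $A^{(2)}_{N-1}$. The map $u\mapsto u_1$ is a homomorphism from $U$ to the self-adjoint matrices.

For $u\in U(k)$ we set
$$W_u=\mathcal H\cap u\mathcal H_k^+,\qquad D_u=\mathcal H/(W_u+\mathcal H^-),\qquad \nu(u)=\#D_u.$$
The number $\nu(u)$ depends only on the coset $U(\mathcal O)u$. We define the *Siegel series* by
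$$b_\pi(T;s)=\sum_{u\in U(\mathcal O)\backslash U(k),\ \nu(u)<\infty}\nu(u)^{-s}\,\psi(\operatorname{tr}Tu_1).\tag{1.1}$$
By Theorem 2.1 below, this is a power series in $Y$ which converges absolutely for $\operatorname{Re}s\ge N$.

**Remark 1.1.** The space $u\mathcal H_k^+$ is the graph of a map $R(u):\mathcal H_k^+\to\mathcal H_k^-$. Since it is isotropic for $\langle\ ,\ \rangle$, the map $R(u)$ is an infinite symmetric matrix, as in A. Givental's formalism [Gi]. The number $\nu(u)$ is the index in $\mathcal H^+$ of $\{y\in\mathcal H^+\mid R(u)y\text{ is integral}\}$, which is Siegel's $\nu(R(u))$.

The next lemma is the counterpart of the law $\nu(g\cdot R)=|\det(CR+D)|^{-1}\nu(R)$ for integral symplectic matrices. It says that $\nu^{-s}$ is the restriction to the big cell of a spherical section induced from $P^-$. We use it only to interpret the results in §5.

**Lemma 1.2.** *Let $g\in G(\mathcal O)$ and $u,u'\in U(k)$ satisfy $gu\in u'P^-(k)$ and $\nu(u)<\infty$. Take $a\ge0$ with $z^{-a}\mathcal H^-\subset g^{-1}\mathcal H^-$. Let $j(g,u)$ be the determinant, in integral bases, of the projection*
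$$g^{-1}\mathcal H_k^-/z^{-a}\mathcal H_k^-\longrightarrow \mathcal H_k^-/z^{-a}\mathcal H_k^-$$
*along $u\mathcal H^+_k$. Then $\nu(u')=|j(g,u)|^{-1}\nu(u)$.*

*Proof.* We have $W_{u'}=gW_u$. Hence the free modules $\mathcal H^-/z^{-a}\mathcal H^-$ and $g^{-1}\mathcal H^-/z^{-a}\mathcal H^-$ embed in the finitely generated module $\mathcal H/(W_u+z^{-a}\mathcal H^-)$ with indices $\nu(u)$ and $\nu(u')$. The ratio of the second index to the first is $|j(g,u)|^{-1}$. ∎

**1.2.** Let $A=\mathcal O$ or $\mathbb F$. A *lattice* is a submodule $W=g\mathcal H_A^+$ with $g\in GL_N(A((z^{-1})))$. It is a direct summand of $\mathcal H_A$ over $A$. Its dual is
$$W^\#=\{y\mid h(W,y)\subset A[z]\}=(g^*)^{-1}\mathcal H_A^+.$$
This is also the annihilator of $W$ for $\langle\ ,\ \rangle$, and $\mathcal H_A/W^\#\cong\operatorname{Hom}_A(W,A)$. We call a self-dual lattice *trivial* if $W\oplus\mathcal H_A^-=\mathcal H_A$. We use the fact that finitely generated projective $A[z]$-modules are free [Se].

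**Lemma 1.3.** (i) *The trivial lattices are the $u\mathcal H_A^+$ with $u\in U(A)$. A self-dual lattice $W$ over $\mathcal O$ is trivial if and only if $\overline W$ is trivial.*

(ii) *If $u\in U(k)$ and $\nu(u)<\infty$, then $W_u$ is a self-dual lattice, and $W_u=up\mathcal H^+$ for some $p\in GL_N(k[z])$ with $\det p\in\mathcal O^\times$. Moreover $\nu(u)=1$ only for $u\in U(\mathcal O)$.*

*Proof.* (i) Let $W$ be trivial, and let $u$ be the matrix whose columns lie in $W$ and have the standard basis as polynomial parts. Then $u\mathcal H_A^+\subset W$, and equality holds because both are complementary to $\mathcal H_A^-$. The matrix $u^*u=1+O(z^{-1})$ is a polynomial, so it is $1$. The converse is clear.

Suppose that $\overline W$ is trivial. The finitely generated module $\mathcal H/(W+\mathcal H^-)$ vanishes by Nakayama's lemma, and $W\cap\mathcal H^-$ vanishes because it is $\pi$-divisible. The other implication is clear.

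(ii) Suppose $\pi^aD_u=0$. An element of $u\mathcal H_k^+$ is determined by its polynomial part, so $\pi^au$ is integral. The case $a=0$ gives the last assertion. Since $u^{-1}=u^*$, the matrix $\pi^au^{-1}$ is integral too. Hence $\Lambda=u^{-1}W_u$ lies between $\pi^a\mathcal H^+$ and $\pi^{-a}\mathcal H^+$.

The module $\Lambda/\pi\Lambda$ embeds in $\mathcal H_{\mathbb F}$, so it is torsion-free over $\mathbb F[z]$. Thus $\Lambda$ is projective, and $\Lambda=p\mathcal H^+$ with $p\in GL_N(k[z])$. The matrix $g=up$ is integral. Its reduction is nonsingular, because $\bar g\mathcal H^+_{\mathbb F}+\mathcal H^-_{\mathbb F}$ has finite codimension.

Now $\det u$ is a unit of $\mathcal O[[z^{-1}]][1/\pi]$ with constant term $1$, hence a unit of $\mathcal O[[z^{-1}]]$. It follows that $\det p\in\mathcal O^\times$ and $g\in GL_N(\mathcal O((z^{-1})))$. Finally $g^*g=p^*p$ lies in $GL_N(\mathcal O[z])$, so $W_u$ is self-dual. ∎

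**1.3.** Let $W$ be a self-dual lattice over $A$ and let $\theta=\pm1$. We say that an $A[z]$-submodule $K\subset W$ has *type* $(\theta,n)$ if $W/K$ is free of rank $n$ over $A$ and the characteristic polynomial $P$ of $z$ on it is congruent to $(z-\theta)^n$ modulo $\pi$. Then $W/K$ has projective dimension at most $1$, so $K$ is a lattice.

The module $K^\#/W$ is dual to $W/K$ and is killed by $P(-z)$. Since $q$ is odd, $P(z)$ and $P(-z)$ generate the unit ideal. Hence there is a unique decomposition
$$K^\#/K=W/K\ \oplus\ W^K/K$$
in which the second summand is killed by $P(-z)$.

The module $W^K$ agrees with $K$ after inverting $P(-z)$, and with $K^\#$ after inverting $P(z)$, so it is a lattice. Since $z$ is skew-adjoint for the perfect pairing $\langle\ ,\ \rangle$ on $K^\#/K$, each summand is its own annihilator, so $W^K$ is self-dual. The submodule $K\subset W^K$ has type $(-\theta,n)$, we have $(W^K)^K=W$, and the construction commutes with reduction.

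For $A=\mathbb F$, the number $a_n$ of submodules of type $(-1,n)$ is given by
$$\sum_{n\ge0}a_nw^n=\prod_{j=0}^{N-1}(1-q^jw)^{-1},\qquad\text{so that}\qquad q^{-n(N-1)}a_n\to\gamma_{N-1}^{-1}.\tag{1.2}$$
Let $p_n(W)$ be the proportion of them for which $W^K$ is trivial.

**Lemma 1.4.** *There is a constant $c>0$ such that $p_n(W)\to c$ as $n\to\infty$, for every self-dual lattice $W$ over $\mathbb F$.*

*Proof.* Let $E=\mathbb F(z^2)$, let $\mathbf G$ be the unitary group of $\bar S$ for $\mathbb F(z)/E$, and let $\mathbf K\subset\mathbf G(\mathbb A_E)$ be the stabilizer of the standard local lattices. Together with $\mathbb F[[z^{-1}]]^N$ at infinity, $W$ is a vector bundle on the projective $z$-line with a unimodular hermitian form.

The determinant of $h$ on $W$ is a constant. Its ratio to $\det\bar S$ is a norm from $\mathbb F((z^{-1}))$, hence a square. Unimodular hermitian lattices over non-dyadic local fields are classified by rank and determinant [Ja], and hermitian spaces satisfy the Hasse principle. So $W$ defines a point of $\mathbf G(E)\backslash\mathbf G(\mathbb A_E)/\mathbf K$. By Lemma 1.3(i), this is the base point exactly when $W$ is trivial.

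Give $\mathbf G(E)\backslash\mathbf G(\mathbb A_E)$ volume $1$, and let $\varphi_0,\varphi_W$ be the characteristic functions of the base point and of the point defined by $W$. The place $v$ given by $z^2=1$ splits, and $\mathbf G(E_v)=GL_N(\mathbb F((z+1)))$. The number $p_n(W)\int\varphi_W$ is the mean of the matrix coefficients $(g\varphi_0,\varphi_W)$ over $a_n$ elements $g\in\mathbf G(E_v)$ representing the sublattices of colength $n$. Only boundedly many of these lie in a given set which is compact modulo the centre, while $a_n\to\infty$.

By the Howe–Moore theorem [HM], matrix coefficients of vectors orthogonal to the $SL_N(E_v)$-invariants tend to $0$ modulo the centre. By strong approximation for the special unitary group [Pr], a function invariant under $SL_N(E_v)$ and $\mathbf K$ factors through the determinant to $U_1(E)\backslash U_1(\mathbb A_E)/\det\mathbf K$. This group is trivial. Indeed, $\det\mathbf K$ is the full maximal compact subgroup because $\bar S$ is diagonalizable, and the divisors of norm-one ideles are generated by those of the functions $P(z)/P(-z)$.

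Hence the projections of $\varphi_0$ and $\varphi_W$ to the invariants are constants, and $p_n(W)\to\int\varphi_0$. ∎

## 2. An integral expression

Let $\mathfrak X_n$ be the set of $(B,v)\in M_n(\mathcal O)\times M_{n,N}(\mathcal O)$ with $\bar B$ unipotent. We normalize the additive Haar measure $dB\,dv$ so that $\mathfrak X_n$ has volume $1$. Put $v^*=S^{-1}\,{}^tv$.

Modulo $\pi$, the map $x\mapsto Bx+x\,{}^tB$ is $2$ plus a nilpotent operator, so it is an automorphism of $\mathrm{Sym}_n(\mathcal O)$. Let $x=x(B,v)$ be the symmetric solution of
$$Bx+x\,{}^tB=vv^*,\tag{2.1}$$
and define a power series in $Y$ by
$$I_n(T;s)=\int_{\mathfrak X_n,\ \det x\ne0}|\det x|^{s-N}\,\psi\bigl(-\operatorname{tr}(Tv^*x^{-1}v)\bigr)\,dB\,dv.$$
Limits of power series are always taken coefficient by coefficient. The following theorem plays the role of [Hi, Theorem 5.2].

**Theorem 2.1.** *We have $\sum_u\nu(u)^{-N}\le c^{-1}$, where $u$ runs as in (1.1). With $c_0=\prod_{j\ge N}(1-q^{-j})$,*
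$$\lim_{n\to\infty}I_n(T;s)=c\,c_0\prod_{i\ge1}\prod_{j=0}^{N-1}(1-q^{-j}Y^{2i})^{-1}\times b_\pi(T;s).$$

We need three lemmas. Put $\rho_{B,v}(\sum y_jz^j)=\sum B^jvy_j$. Call $(B,v)\in\mathfrak X_n$ *primitive* if $\rho_{B,v}:\mathcal H^+\to\mathcal O^n$ is onto. The kernels of these surjections are the submodules of $\mathcal H^+$ of type $(1,n)$.

**Lemma 2.2.** *Let $(B,v)$ be primitive, $\rho=\rho_{B,v}$ and $K=\ker\rho$. Then*
$$(\mathcal H^+)^K=\{\,y-v^*(z+{}^tB)^{-1}\eta\ \mid\ y\in\mathcal H^+,\ \eta\in\mathcal O^n,\ \rho(y)=x\eta\,\}.\tag{2.2}$$
*This lattice meets $\mathcal H^-$ in $0$ if and only if $\det x\ne0$. In that case*
$$u=u(B,v)=1-v^*(z+{}^tB)^{-1}x^{-1}v$$
*lies in $U(k)$, and $W_u=(\mathcal H^+)^K$, $\nu(u)=|\det x|^{-1}$, $u_1=-v^*x^{-1}v$.*

*Proof.* For $y\in\mathcal H^+$ we have $\langle y,\,v^*(z+{}^tB)^{-1}\eta\rangle={}^t\eta\,\rho(y)$. Hence $K^\#$ consists of the elements $y-v^*(z+{}^tB)^{-1}\eta$ with $y\in\mathcal H^+$ and $\eta\in\mathcal O^n$, and this expression is unique.

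In the coordinates $(\xi,\eta)=(\rho(y),\eta)$ on $K^\#/K$, multiplication by $z$ is
$$(\xi,\eta)\mapsto(B\xi-vv^*\eta,\ -{}^tB\eta).$$
By (2.1), the graph $\xi=x\eta$ is a $z$-stable complement of $\mathcal H^+/K$. This proves (2.2), and the assertion on $\mathcal H^-$ follows.

Let $\det x\neq0$. The $k$-span of (2.2) is a $k[z]$-module complementary to $\mathcal H_k^-$ which contains the columns of $u$. So it equals $u\mathcal H_k^+$. Since $h$ takes polynomial values on it, $u^*u=1$. Since a lattice is a direct summand of $\mathcal H$, the lattice (2.2) is $W_u$. Finally $\rho$ induces $D_u\cong\mathcal O^n/x\mathcal O^n$. ∎

**Lemma 2.3.** *On the set of $(B,v)\in M_n(\mathcal O)\times M_{n,N}(k)$ with $\bar B$ unipotent and $\det x\ne0$, the map*
$$\iota(B,v)=(B',v')=({}^tB,\ x^{-1}v)$$
*is an involution, and $dB\,dv=|\det x|^N\,dB'\,dv'$.*

*Proof.* Fix $B$. For an invertible symmetric matrix $y$, put $(y',v')=(y^{-1},y^{-1}v)$ and
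$$e=By+y\,{}^tB-vv^*,\qquad e'={}^tBy'+y'B-v'v'^*=y^{-1}ey^{-1}.$$
Taking $e=0$, we see that $x(B',v')=x^{-1}$, so $\iota$ is an involution.

The Jacobian of $(y,v)\mapsto(y',v')$ has absolute value $|\det y|^{-n-1-N}$. The changes of coordinates to $(e,v)$ and $(e',v')$ preserve measure. Along $e=0$, the differential in these coordinates is block triangular, and the block $\partial e'/\partial e$ contributes $|\det x|^{-n-1}$. The other block therefore contributes $|\det x|^{-N}$. ∎

For $B\in M_n(\mathcal O)$, put $\zeta(B)=\sum_MY^{2\ell(\mathcal O^n/M)}$, where $M$ runs over the $B$-stable submodules of finite index in $\mathcal O^n$.

**Lemma 2.4.** *The mean of $\zeta(B)$ over the lifts of a given $\bar B\in M_n(\mathbb F)$ is*
$$\sum_{F_1\subset F_2\subset\cdots}Y^{2\sum_i\operatorname{codim}F_i},$$
*where the $F_i$ are $\bar B$-stable subspaces of $\mathbb F^n$, equal to $\mathbb F^n$ for large $i$.*

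*Proof.* To a submodule $M$ of finite index attach the flag in which $F_i$ is the reduction of $\mathcal O^n\cap\pi^{1-i}M$. Let $\mathfrak A=\{B\in M_n(\mathcal O)\mid BM\subset M\}$. In a basis adapted to $M$ one sees that $\ell(\mathcal O^n/M)=\sum\operatorname{codim}F_i$, and that $\mathfrak A$ reduces onto the stabilizer of the flag.

Hence $1+\pi M_n(\mathcal O)$ acts transitively on the submodules with this flag. Their number is the index of $\mathfrak A\cap\pi M_n(\mathcal O)$ in $\pi M_n(\mathcal O)$. If $\bar B$ preserves the flag, this index is the reciprocal of the probability that a lift of $\bar B$ lies in $\mathfrak A$. Otherwise no lift does. ∎

*Proof of Theorem 2.1.* First we reduce to primitive pairs. If $\det x\ne0$, the image of $\rho_{B,v}$ has rank $n$, because (2.1) can be solved inside that image. Write the image as $g\mathcal O^n$, and put $(B,v)=(gB_1g^{-1},gv_1)$. Then $(B_1,v_1)$ is primitive, and $B$ is integral exactly when ${}^tB_1$ preserves ${}^tg\,\mathcal O^n$. We have $x=gx_1{}^tg$ and $dB\,dv=|\det g|^NdB_1dv_1$, while $v^*x^{-1}v$ is unchanged. Integrating over the integral matrices $g$ with the Haar measure of $GL_n(k)$, we get
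$$I_n(T;s)=\int_{\text{primitive},\ \det x\neq 0}|\det x|^{s-N}\,\psi\bigl(\operatorname{tr}Tu(B,v)_1\bigr)\,\zeta({}^tB)\,dB\,dv.\tag{2.3}$$

Next fix $u_0$ with $\nu(u_0)<\infty$, and put $W=W_{u_0}$. Let $\mathfrak X(u_0)$ be the set of primitive pairs with $u(B,v)\in U(\mathcal O)u_0$. For $B'\in M_n(\mathcal O)$ with unipotent reduction and $v'\in M_{n,N}(k)$, define $\rho':W\to k^n$ by $\rho'(u_0y)=\rho_{-B',v'}(y)$. Let $\mathfrak Z$ be the set of $(B',v')$ with $\rho'(W)=\mathcal O^n$. Let $\mathfrak Z_0\subset\mathfrak Z$ be the subset on which $W^{\ker\rho'}$ is trivial. These sets depend only on the coset of $u_0$. We claim that
$$\iota(\mathfrak X(u_0))=\mathfrak Z_0.\tag{2.4}$$

Given $(B,v)\in\mathfrak X(u_0)$, we may take $u_0=u(B,v)$. The coordinate $\eta$ in (2.2) maps $W$ onto $\mathcal O^n$ with kernel $K$. It carries $z$ to $-{}^tB$, and its $k$-linear extension carries the columns of $u_0$ to those of $x^{-1}v$. So it is the map $\rho'$ attached to $\iota(B,v)$, and $W^K=\mathcal H^+$ is trivial.

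Conversely, let $(B',v')\in\mathfrak Z_0$ and $K=\ker\rho'$. By Lemma 1.3(i), we may change $u_0$ in its coset so that $W^K=\mathcal H^+$. Then $K=\ker\rho_{B,v}$ for a primitive pair, and $W=(\mathcal H^+)^K$. Since $W\cap\mathcal H^-=0$, Lemma 2.2 gives $\det x\ne0$ and $u_0=u(B,v)$. The pairs $\iota(B,v)$ and $(B',v')$ define surjections with the same kernel, so they agree after a change of basis of $\mathcal O^n$. This proves (2.4).

By (2.3), (2.4) and Lemma 2.3, the contribution of $\mathfrak X(u_0)$ to $I_n$ is
$$\nu(u_0)^{-s}\,\psi(\operatorname{tr}T(u_0)_1)\int_{\mathfrak Z_0}\zeta(B')\,dB'\,dv'.\tag{2.5}$$

To compute the integral, write $W=u_0p\mathcal H^+$ as in Lemma 1.3(ii), and let $v''$ be the matrix of values of $\rho'$ on the columns of $u_0p$. The linear map $v'\mapsto v''$ is a block matrix with commuting blocks $p_{ab}(-B')$. Its determinant is therefore $(\det p)^n$, a unit. So $(B',v')\mapsto(B',v'')$ carries $\mathfrak Z$ onto the set of primitive pairs and preserves measure.

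By Lemma 1.3(i), membership in $\mathfrak Z_0$ depends only on the reduction $(\bar B',\bar v'')$. There are $q^{n(n-1)}$ unipotent matrices over $\mathbb F$, so each reduction has measure $q^{-n(n-1)-nN}$. Each submodule $\bar K\subset\overline W$ of type $(-1,n)$ comes from $\#GL_n(\mathbb F)$ reductions.

Now apply Lemma 2.4. Its flags are the chains $\bar K\subset K_1\subset K_2\subset\cdots\subset\overline W$. Let $\ell_i$ be the colength of $K_i$. Since $K_1$ and $\overline W^{K_1}$ agree at $z=-1$, the $\bar K\subset K_1$ correspond to the submodules $K'\subset\overline W^{K_1}$ of type $(-1,n-\ell_1)$, and $(\overline W^{K_1})^{K'}=\overline W^{\bar K}$. Therefore
$$\int_{\mathfrak Z_0}\zeta(B')\,dB'dv'=\gamma_nq^{-n(N-1)}\sum_{K_1\subset K_2\subset\cdots}Y^{2\sum\ell_i}\,a_{n-\ell_1}\,p_{n-\ell_1}(\overline W^{K_1}).\tag{2.6}$$

The constant term shows that $\mathfrak X(u_0)$ occupies the proportion $\nu(u_0)^{-N}p_n(\overline W)$ of all primitive pairs. These sets are disjoint, so Lemma 1.4 and Fatou's lemma give $\sum\nu(u)^{-N}\le c^{-1}$. In particular, only finitely many cosets have a given value of $\nu$.

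Each power of $Y$ in $I_n$ thus involves finitely many cosets and chains, independently of $n$, and we may pass to the limit term by term. Put $d_i=\ell_i-\ell_{i+1}$. There are $\prod a_{d_i}$ chains with given $d_i$, and $\ell_1=\sum d_i$, $\sum\ell_i=\sum id_i$. By (1.2) and Lemma 1.4, the limit of (2.6) is
$$c\,c_0\prod_{i\ge1}\sum_{d\ge0}a_d\,(q^{1-N}Y^{2i})^d=c\,c_0\prod_{i\ge1}\prod_{j=0}^{N-1}(1-q^{-j}Y^{2i})^{-1}.$$
This does not depend on $u_0$. Summing (2.5) over the cosets, we obtain the theorem. ∎

**Remark 2.5.** The formula for $u(B,v)$ and the involution $\iota$ are familiar over $\mathbb C$ from the realization theory of unitary rational matrix functions [AG]. Equation (2.1) is a form of the ADHM equation [ADHM]. The relation between loop group integrals and bundles on surfaces goes back to [Ka] and [BFK].

## 3. Reduction to finite modules

**3.1.** A *triple* $\mathbf D=(D,\beta,\phi)$ consists of a finite $\mathcal O$-module $D$, a perfect symmetric form $\beta:D\times D\to k/\mathcal O$, and a self-adjoint endomorphism $\phi$. Giving $\phi$ is the same as giving an arbitrary symmetric form $\beta\phi=\beta(\cdot,\phi\,\cdot)$. We put
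$$\mu(\mathbf D)=\frac1{\#D\cdot\#\operatorname{Aut}\mathbf D}.$$
Sums over triples are taken over isomorphism classes.

For a symmetric form $\alpha$ on a finite module $M$, put $\mathfrak g(\alpha)=(\#M)^{-1/2}\sum_{y\in M}\psi(\alpha(y,y))$. On $D\otimes\mathcal O^N$ consider the form $\alpha_T=\beta\phi\otimes S-\beta\otimes ST$, and set
$$J(T;s)=\sum_{\mathbf D}\mu(\mathbf D)\,\mathfrak g(\alpha_T)\,Y^{\ell(D)}.$$
Each coefficient of $J$ is a finite sum. Euler's identity $\sum_aw^a/\prod_{j=1}^a(1-q^{-2j})=\prod_{j\ge0}(1-q^{-2j}w)^{-1}$ gives
$$\Theta(w):=\sum_{r\ge0}\frac{\sigma_r}{\gamma_r}w^r=\frac1{1-w}\prod_{j\ge1}(1-q^{-2j}w^2)^{-1}.\tag{3.1}$$

**Theorem 3.1.** *For every self-adjoint $T\in M_N(\mathcal O)$,*
$$b_\pi(T;s)=J(T;s)\prod_{i\ge1}\Bigl\{\Theta(\epsilon^{i+1}q^{-m}Y^i)^{-1}\prod_{j=0}^{N-1}(1-q^{-j}Y^{2i})\Bigr\}.$$
*Moreover $c=(1+\epsilon q^{-m})^{-1}\prod_{j=1}^m(1-q^{1-2j})$.*

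We first collect some counting lemmas. For $\mathcal O=\mathbb Z_p$, the first is [CKLPW, Theorem 2].

**Lemma 3.2.** *Let $\beta$ be a perfect symmetric form on $D$, and let $r=\dim D/\pi D\le n$. The set of $x\in\mathrm{Sym}_n(\mathcal O)$ with $(\mathcal O^n/x\mathcal O^n,\,x^{-1})\cong(D,\beta)$ has volume*
$$\frac{\gamma_n\,\sigma_{n-r}}{\gamma_{n-r}\cdot\#D\cdot\#\operatorname{Aut}(D,\beta)}.$$

*Proof.* There are $(\#D)^n\gamma_n/\gamma_{n-r}$ surjections $\mathcal O^n\to D$. Fix one, and choose a basis whose last $n-r$ vectors lie in its kernel. It induces an isometry from the cokernel of an integral $x$ exactly when $x^{-1}$ lies in the coset of $\mathrm{Sym}_n(\mathcal O)$ given by the pull-back of $\beta$.

For a matrix in this coset, the upper left $r\times r$ block has inverse divisible by $\pi$, and the other blocks are integral. Its inverse is therefore integral exactly when the lower right block is unimodular, which has probability $\sigma_{n-r}$. Finally $dx=(\#D)^{-n-1}d(x^{-1})$, and each $x$ has been counted $\#\operatorname{Aut}(D,\beta)$ times. ∎

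Write $D=\bigoplus_i(\mathcal O/\pi^i)^{r_i}$. The $i$-th diagonal block of a symmetric form, multiplied by $\pi^i$ and reduced, is its $i$-th *residual form*. A form is perfect if and only if all its residual forms are nonsingular.

The map $\bar\phi$ on $D/\pi D$ is block triangular, with diagonal blocks $\phi_i$. Thus $\mathbf D$ has residual triples $\mathbf E_i=(\mathbb F^{r_i},\beta_i,\phi_i)$, well defined up to isomorphism. We regard them as triples killed by $\pi$, and reserve the letter $\mathbf E$ for such triples.

**Lemma 3.3.** (i) *For functions $F_i$ with $F_i(0)=1$, one has, formally,*
$$\sum_{\mathbf D}\mu(\mathbf D)\prod_{i\ge1}F_i(\mathbf E_i)=\prod_{i\ge1}\sum_{\mathbf E}\mu(\mathbf E)F_i(\mathbf E),\qquad \sum_{\mathbf E}\mu(\mathbf E)w^{\dim\mathbf E}=\Theta(w).$$

(ii) *For fixed $D$, $\beta$ and $(\phi_i)$, the matrix $\bar\phi$ is uniformly distributed among the block triangular matrices with diagonal blocks $\phi_i$.*

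*Proof.* The number of pairs of symmetric forms on $D$ is $\#D\cdot\#\operatorname{End}D$, and $\#\operatorname{Aut}D=\#\operatorname{End}D\cdot\prod\gamma_{r_i}$. So the contribution of $D$ to the first sum is $\prod\gamma_{r_i}^{-1}$ times the mean of $\prod F_i$ over all pairs of forms, where a pair counts as $0$ unless its first form is perfect. The residual forms are independent and uniformly distributed, and (i) follows.

For (ii), we may take $\beta$ block diagonal, since $q$ is odd. The components $(\mathcal O/\pi^j)^{r_j}\to(\mathcal O/\pi^i)^{r_i}$ of $\phi$ with $i<j$ are then arbitrary, and they determine those with $i>j$. ∎

Diagonalization and the values of the quadratic Gauss sums modulo $\pi^i$ give, for a perfect form $\alpha$ with residual forms $\alpha_i$,
$$\mathfrak g(\alpha)=\prod_{i\text{ odd}}\chi(\det\alpha_i)\,\mathfrak g_0^{\dim\alpha_i},\qquad \mathfrak g_0^2=\chi(-1).\tag{3.2}$$
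Since $N$ is even, it follows that
$$\mathfrak g(\alpha_T)=\prod_{i\text{ odd}}\chi\bigl(\det f(\phi_i)\bigr)\qquad\text{if }f(\phi)\text{ is invertible}.\tag{3.3}$$

For $\phi\in M_n(\mathbb F)$, put
$$\omega(\phi)=q^{-n(n-1)/2}\sum_{B\text{ unipotent}}\bar\psi(-2\operatorname{tr}B\phi).$$
Up to the factor $\bar\psi(-2\operatorname{tr}\phi)$, this is T. A. Springer's Steinberg function [Sp].

**Lemma 3.4.** (i) *The mean of $\omega$ over the block triangular matrices with diagonal blocks $\phi_i$ is $\prod\omega(\phi_i)$. In particular, $\omega(\phi_0\oplus\phi_1)=\omega(\phi_0)\omega(\phi_1)$ if $\phi_0$ is nilpotent and $\phi_1$ is invertible.*

(ii) *We have $\omega(0)=q^{n(n-1)/2}$, and $\omega(\phi)=0$ for nilpotent $\phi\ne0$.*

(iii) *We have* $\displaystyle\sum_{\mathbf E,\ \phi\text{ invertible}}\mu(\mathbf E)\,\omega(\phi)\,(qw)^{\dim\mathbf E}=\Theta(w)^{-1}.$

*Proof.* (i) Averaging restricts $B$ to the block triangular matrices, and such a matrix is unipotent exactly when its diagonal blocks are. In the special case, all the matrices averaged over are conjugate.

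(ii) The value at $0$ comes from the number of unipotent matrices. By (i), the sum of $\omega$ over the nilradical of any parabolic subalgebra is $\omega(0)$. A nilpotent $\phi$ lies in the nilradical attached to the flag $(\ker\phi^j)$, and every element of this nilradical is conjugate to $\phi$ or has smaller Jordan type. The vanishing follows by induction.

(iii) Consider the same sum over all $\mathbf E$. Summing $\omega(\phi)$ over the self-adjoint $\phi$ restricts $B$ to the skew-adjoint matrices. In positive dimension none of these is unipotent, so the total is $1$.

By (i), the total is the product of the sums over nilpotent and over invertible $\phi$. By (ii), the former is
$$\sum_r\frac{\sigma_r}{\gamma_r}\,q^{-r(r+1)/2}\,q^{r(r-1)/2}\,(qw)^r=\Theta(w).$$
This proves (iii). ∎

**3.2.** *Proof of Theorem 3.1.* Regard $x$ as an independent variable in $\mathrm{Sym}_n(\mathcal O)$. For a fixed value of $|\det x|$, the integrand of $I_n$, extended by zero, is locally constant in $(x,v)$. We may therefore detect (2.1) by a finite Fourier expansion:
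$$I_n=\sum_{\Phi\in\mathrm{Sym}_n(k/\mathcal O)}\ \int|\det x|^{s-N}\,\psi\bigl(\operatorname{tr}(v^*\Phi v-Tv^*x^{-1}v)-2\operatorname{tr}(Bx\Phi)\bigr)\,dB\,dv\,dx.$$
The mean over $B$ vanishes unless $\pi x\Phi$ is integral, and then it equals $q^{-n(n-1)/2}\omega(\overline{\pi x\Phi})$. In the variable $vS^{-1}\in\mathcal O^n\otimes\mathcal O^N$, the remaining phase is the form $\Phi\otimes S-x^{-1}\otimes ST$.

Let $A_n$ be the part of $I_n$ on which $x\Phi$ itself is integral. There $(\mathcal O^n/x\mathcal O^n,\,x^{-1},\,x\Phi)$ is a triple, and the admissible $\Phi$ correspond bijectively to the self-adjoint endomorphisms. The mean over $B$ is $1$, the mean over $v$ is $q^{-m\ell(D)}\mathfrak g(\alpha_T)$, and $|\det x|^{s-N}=(q^mY)^{\ell(D)}$. By Lemma 3.2,
$$\lim_{n\to\infty}A_n=\sigma_\infty\,J(T;s).\tag{3.4}$$

For the whole of $I_n$ we use instead the triple $(\mathcal O^n/\pi x\mathcal O^n,\,(\pi x)^{-1},\,\pi x\Phi)$, which has exactly $n$ generators. The phase is now $\alpha_{\pi T}$, and $dx=q^{n(n+1)/2}d(\pi x)$. Lemma 3.2 with $r=n$ gives
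$$\frac{I_n}{\gamma_n}=\sum_{\dim D/\pi D=n}\mu(\mathbf D)\,\omega(\bar\phi)\,\mathfrak g(\alpha_{\pi T})\,q^{(1-m)n}\,Y^{\ell(D)-n}.\tag{3.5}$$

Every triple is uniquely the orthogonal sum of one with $\phi$ nilpotent and one with $\phi$ invertible, and the summand of (3.5) is multiplicative for this decomposition. By Lemma 3.4(ii), the terms with $\phi$ nilpotent add up to $A_n/\gamma_n$. Let $C_n$ be the sum of the terms with $\phi$ invertible. Then
$$\frac{I_n}{\gamma_n}=\sum_{r=0}^nC_r\,\frac{A_{n-r}}{\gamma_{n-r}}.\tag{3.6}$$

For invertible $\phi$, formula (3.3) applied to $\pi T$ gives $\mathfrak g(\alpha_{\pi T})=\epsilon^{\ell(D)}$. By Lemmas 3.3(ii) and 3.4(i), we may replace $\omega(\bar\phi)$ by $\prod\omega(\phi_i)$. Lemmas 3.3(i) and 3.4(iii) then give
$$\sum_{r\ge0}C_r\,w^r=\prod_{i\ge0}\Theta(\epsilon^{i+1}q^{-m}Y^iw)^{-1}.$$
By (3.1), the coefficient of each power of $Y$ on the right is an entire function of $w$. So we may let $n\to\infty$ in (3.6) by dominated convergence, and (3.4) yields
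$$\lim_{n\to\infty}I_n=\sigma_\infty\,J(T;s)\prod_{i\ge0}\Theta(\epsilon^{i+1}q^{-m}Y^i)^{-1}.$$

We compare this with Theorem 2.1. The constant terms give $c\,c_0=\sigma_\infty\Theta(\epsilon q^{-m})^{-1}$, which is the stated value of $c$. Dividing by the constant terms gives the stated formula. ∎

## 4. Explicit formula

In this section we assume that $\bar f$ is separable. Let $P_C(w)$ be the numerator of the zeta function of the smooth projective curve $y^2=\bar f(\lambda)$ over $\mathbb F$.

**Theorem 4.1.** *We have*
$$b_\pi(T;s)=\prod_{i\text{ odd}}P_C(q^{-1}Y^i)\,(1-\epsilon q^{-1}Y^i)(1-q^{-m}Y^i)\times\prod_{i\text{ even}}\frac{(1-\epsilon q^{-m}Y^i)\prod_{j=1}^m(1-q^{1-2j}Y^i)}{1-q^{-2m}Y^i},$$
*where $i$ runs over positive integers.*

The proof factors $J(T;s)$ over the closed points $\lambda$ of the affine line over $\mathbb F$. Every triple is the orthogonal sum of its primary parts for $\phi$, so $J=\prod_\lambda J_\lambda$.

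Let $\lambda$ have degree $d$, let $\mathcal O_\lambda$ be the unramified extension of $\mathcal O$ of degree $d$, and let $\tilde\lambda\in\mathcal O_\lambda$ lift a geometric point of $\lambda$. By Hensel's lemma, the $\lambda$-primary triples are the same as the triples over $\mathcal O_\lambda$ with $\phi-\tilde\lambda$ nilpotent. The forms correspond by the trace. This preserves $\mu$ and the Gauss sums, and replaces $(q,Y)$ by $(q^d,Y^d)$. We write $\chi_\lambda$ for the quadratic character of the residue field of $\lambda$, and use the identity
$$\prod_\lambda(1-w^{\deg\lambda})^{-1}=(1-qw)^{-1}.\tag{4.1}$$

**Lemma 4.2.** *We have*
$$\mathcal N_q(w):=\sum_{\mathbf E,\ \phi\text{ nilpotent}}\mu(\mathbf E)\,w^{\dim\mathbf E}=\frac1{1-q^{-1}w}\prod_{j\ge1}(1-q^{-2j-1}w^2)^{-1}.$$

*Proof.* Primary decomposition gives $\Theta(w)=\prod_\lambda\mathcal N_{q^{\deg\lambda}}(w^{\deg\lambda})$ for every odd prime power $q$. These identities determine all the $\mathcal N_q$, by induction on the degree in $w$. By (3.1) and (4.1), the stated products satisfy them. ∎

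**Lemma 4.3.** *For every closed point $\lambda$, of degree $d$,*
$$J_\lambda=\prod_{i\text{ odd}}\bigl(1-\chi_\lambda(\bar f(\lambda))\,q^{-d}Y^{di}\bigr)^{-1}\ \prod_{i\ge1}\prod_{j\ge0}\bigl(1-q^{-d(2j+1)}Y^{2di}\bigr)^{-1}.\tag{4.2}$$

*Proof.* We may assume $d=1$. Suppose first that $\delta=\chi(\bar f(\lambda))\ne0$. Then $\mathfrak g(\alpha_T)=\delta^{\ell(D)}$ by (3.3). Lemma 3.3 gives $J_\lambda=\prod_i\mathcal N_q((\delta Y)^i)$, which is (4.2).

Suppose now that $\bar f(\lambda)=0$. The zero is simple, so after translating $T$ and $\phi$ we may assume $\lambda=0$ and $f(0)=0$. Then $\mathcal O^N$ is the orthogonal sum of the line $\ker T$ and a summand of odd rank on which $T$ is invertible. By (3.2), there are units $a,a'$, independent of the triple, such that $\mathfrak g(\alpha_T)=\mathfrak g(a\beta\phi)\,\mathfrak g(a'\beta)$ for nilpotent $\phi$.

Scaling $\beta$ and $\phi$ by units permutes these triples and preserves $\mu$. Hence $J_0$ is the Euler factor at $0$ of
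$$J'=\sum_{\mathbf D}\mu(\mathbf D)\,\mathfrak g(\beta\phi)\,\mathfrak g(-\beta)\,Y^{\ell(D)}.$$

We evaluate $J'$ directly. For fixed $(D,\beta)$, the form $\beta\phi$ runs over all symmetric forms. An element of $D$ is isotropic for all of them exactly when its coordinates in each $\mathcal O/\pi^i$ are divisible by $\pi^{\lceil i/2\rceil}$. So the mean of $\mathfrak g(\beta\phi)$ is $\prod_{i\text{ odd}}q^{-r_i/2}$.

Next, the mean of $\mathfrak g(-\beta)$ over the nonsingular forms on $\mathbb F^r$ is $0$ for odd $r$. For $r=2e$, the Gauss sum is $1$ on split forms and $-1$ on the others. Their numbers are in the ratio $(q^e+1):(q^e-1)$, so the mean is $q^{-e}$.

Thus, in Lemma 3.3, an even index $i$ contributes $\Theta(Y^i)$, and an odd one contributes
$$\sum_e\frac{\sigma_{2e}}{\gamma_{2e}}\,(q^{-2}Y^{2i})^e=\prod_{j\ge1}(1-q^{-2j}Y^{2i})^{-1}.$$
We obtain
$$J'=\prod_{i\ge1}\prod_{j\ge0}(1-q^{-2j}Y^{2i})^{-1}.\tag{4.3}$$

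As in the first case, (3.2) shows that the Euler factor of $J'$ at $\lambda\ne0$ is the right side of (4.2) with $\bar f(\lambda)$ replaced by $\lambda$. Since $y^2=\lambda$ is an affine line, $\prod_{\lambda\ne0}(1-\chi_\lambda(\lambda)w^{\deg\lambda})^{-1}=1$. By (4.1), the product of these right sides over all $\lambda$, including $0$, is also (4.3). Hence the factors at $0$ agree. ∎

*Proof of Theorem 4.1.* The product $\prod_\lambda(1-\chi_\lambda(\bar f(\lambda))w^{\deg\lambda})^{-1}$ is the zeta function of the affine curve $y^2=\bar f(\lambda)$ divided by that of the line. The points at infinity contribute $(1-w)^{-1}(1-\epsilon w)^{-1}$ to the zeta function of the projective curve, so the product equals $P_C(w)(1-\epsilon w)$. By Lemma 4.3 and (4.1),
$$J(T;s)=\prod_{i\text{ odd}}P_C(q^{-1}Y^i)(1-\epsilon q^{-1}Y^i)\ \prod_{i\ge1}\prod_{j\ge0}(1-q^{-2j}Y^{2i})^{-1}.$$
By (3.1), the $i$-th factor in braces in Theorem 3.1 is
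$$(1-\epsilon^{i+1}q^{-m}Y^i)\prod_{j>m}(1-q^{-2j}Y^{2i})\prod_{j=0}^{2m-1}(1-q^{-j}Y^{2i}).$$
On multiplying, the factors $(1-q^{-2j}Y^{2i})^{-1}$ cancel except for $j=m$, and we get the stated formula. ∎

**Remark 4.4.** Two special cases can be compared with earlier work. The coefficient of $q^{-s}$ in (1.1) is $q\,\#Z(\mathbb F)-\#Q(\mathbb F)$, where $Q\subset\mathbb P^{N-1}$ is the quadric of $S$, and $Z$ is its intersection with the quadric of $ST$. For this coefficient, Theorem 4.1 is A. Weil's count of points on an intersection of two quadrics [We].

For $N=2$ and $\epsilon=1$, the group is essentially the loop group of $SL_2$, and the formula reads
$$\prod_{i\text{ odd}}(1-q^{-1}Y^i)^2\prod_{i\text{ even}}(1-q^{-1}Y^i)\times\prod_{i\text{ even}}\frac{1-q^{-1}Y^i}{1-q^{-2}Y^i}.$$
Here one sees the product over positive roots in the affine Casselman–Shalika formula [Pa], and the correction factor of [BFK].

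**Remark 4.5.** Summing over the Jordan type of one of two commuting operators, as in Lemma 3.3, is the method of W. Feit and N. Fine [FF]. It was extended to modules over $\mathcal O[\lambda]$, without forms, by Y. Huang [Hu].

## 5. An application to Hasse–Weil $L$-functions

Let $F$ be a global field of characteristic different from $2$, and let $\psi$ be a nontrivial character of $\mathbb A_F/F$. Let $S\in GL_N(F)$ be symmetric, and let $T\in M_N(F)$ be self-adjoint with $f$ separable. Let $C$ be the smooth projective curve $y^2=f(\lambda)$. We now write $\epsilon$ for the Hecke character attached to $F(\sqrt{(-1)^m\det S})$.

Choose a nonempty finite set $\Sigma$ of places, containing the archimedean ones, outside which the hypotheses of §1 and §4 hold. Let $\mathcal O_\Sigma$ be the ring of $\Sigma$-integers, and put $F_\Sigma=\prod_{v\in\Sigma}F_v$. Let $\xi$ be a unitary Hecke character unramified outside $\Sigma$. All $L$-functions below omit the places in $\Sigma$. In particular,
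$$L(s,C\otimes\xi)=\prod_{v\notin\Sigma}P_{C,v}\bigl(\xi(\mathfrak p_v)q_v^{-s}\bigr)^{-1},$$
which converges absolutely for $\operatorname{Re}s>3/2$ and has critical line $\operatorname{Re}s=1$.

Let $U(F)_{\rm fin}$ be the set of $u\in U(F)$ for which $\nu_v(u)$ is finite for all $v\notin\Sigma$ and equal to $1$ for almost all $v$. Such an element has the denominator ideal $\mathfrak n(u)=\prod_{v\notin\Sigma}\mathfrak p_v^{\log_{q_v}\nu_v(u)}$. We define the negative Eisenstein series as the measure
$$E(s,\xi)=\sum_{u\in U(\mathcal O_\Sigma)\backslash U(F)_{\rm fin}}\xi(\mathfrak n(u))\,\mathrm N\mathfrak n(u)^{-s}\,\delta_u$$
on the compact space $U(\mathcal O_\Sigma)\backslash U(F_\Sigma)$. Its $T$-th Fourier coefficient is
$$E_T(s,\xi)=\int\psi_\Sigma(-\operatorname{tr}Tu_1)\,dE(s,\xi).$$

This is the counterpart of the classical measure $\sum_R\nu(R)^{-s}\delta_R$, whose integral against $\det(Z+R)^{-s}$ is the big-cell part of the Siegel Eisenstein series. Its automorphy comes from Lemma 1.2. For instance, if $\mathcal O_\Sigma$ is principal, $g\in G(\mathcal O_\Sigma)$ and $gu\in u'P^-(F)$, then $\mathfrak n(u')=j(g,u)\,\mathfrak n(u)$. So the masses transform by the factor $\xi_\Sigma(j)^{-1}|j|_\Sigma^{-s}$.

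**Theorem 5.1.** *For $\operatorname{Re}s>N$, the series $E(s,\xi)$ is a finite complex measure. With $t=s-m$,*
$$E_T(s,\xi)=\Delta(t,\xi)\prod_{i\text{ odd}}L(it+1,\,C\otimes\xi^i)^{-1},$$
*where*
$$\Delta(t,\xi)=\prod_{i\text{ odd}}\frac1{L(it+1,\epsilon\xi^i)\,L(it+m,\xi^i)}\ \prod_{i\text{ even}}\frac{L(it+2m,\xi^i)}{L(it+m,\epsilon\xi^i)\prod_{j=1}^mL(it+2j-1,\xi^i)}.$$

*Proof.* The set $U(\mathcal O_\Sigma)\backslash U(F)_{\rm fin}$ injects into the restricted product of the local sets of cosets occurring in (1.1). We show that this map is onto.

Let $U_j$ be the subgroup of elements congruent to $1$ modulo $z^{-j}$. By the Cayley transform, $U_j/U_{j+1}$ is the additive group of self-adjoint matrices for odd $j$, and of skew-adjoint matrices for even $j$. This holds over $F$, $F_v$ and $\mathcal O_v$ for $v\notin\Sigma$.

Let $(u_v)$ be given, with $u_v=1$ for almost all $v$. Suppose that $u\in U(F)$ satisfies $u_vu^{-1}\in U(\mathcal O_v)U_j(F_v)$ for all $v\notin\Sigma$. The resulting classes in $(U_j/U_{j+1})(F_v)$ are integral for almost all $v$. By additive strong approximation, we can multiply $u$ on the left by an element of $U_j(F)$ so that the condition holds for $j+1$. These corrections converge $z^{-1}$-adically, which proves surjectivity.

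By Theorems 2.1 and 3.1, $\sum\nu_v(u)^{-N}\le1+O(q_v^{-1})$. Hence, for $\sigma>N$,
$$\sum\nu_v(u)^{-\sigma}=1+O(q_v^{-1-(\sigma-N)}),$$
which gives the convergence. For $u\in U(F)$ we have $\psi_\Sigma(-\operatorname{tr}Tu_1)=\prod_{v\notin\Sigma}\psi_v(\operatorname{tr}Tu_1)$. So $E_T(s,\xi)$ is the product of the local Siegel series at $Y=\xi(\mathfrak p_v)q_v^{-t}$, and Theorem 4.1 applies. ∎

**Corollary 5.2.** *Let $C_0$ be any curve $y^2=f_0(\lambda)$ over $F$, with $f_0$ separable of degree $N$. There are $S$, $T$, $\Sigma$ and a character $\xi_0$ with $\xi_0^2=1$ such that, for every $\xi$ as above,*
$$E_T(s,\xi\xi_0)=\Delta(t,\xi\xi_0)\prod_{i\text{ odd}}L(it+1,\,C_0\otimes\xi^i)^{-1}.$$
*This applies to every elliptic curve and every double cover of $\mathbb P^1$ over $F$.*

*Proof.* Let $a$ be the leading coefficient of $f_0$. On $F[\lambda]/(f_0)$, let $T$ be multiplication by $\lambda$, and let $S(y,y')$ be the coefficient of $\lambda^{N-1}$ in $yy'$. This is the usual construction of a pencil with given discriminant (cf. [BGW]). Then $\det S=(-1)^m$ and $f=f_0/a$. So $C_0$ is the twist of $C$ by the character $\xi_0$ of $F(\sqrt a)$, and $\xi_0^i=\xi_0$ for odd $i$. Every double cover of $\mathbb P^1$ has a model of even degree after a change of the coordinate $\lambda$. ∎

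**Corollary 5.3.** *The function $E_T(s,\xi)$ extends holomorphically, without zeros, to $\operatorname{Re}s>m+\frac12$. For $0\le\delta<\frac12$, the following are equivalent:*

(a) *$E_T(s,\xi^i)$ extends meromorphically to $\operatorname{Re}s>m+\delta$ for all odd $i>0$;*

(b) *$L(s,C\otimes\xi^i)$ extends meromorphically to $\operatorname{Re}s>1+\delta$ for all odd $i>0$.*

*The same holds with "meromorphically" replaced by "holomorphically and without zeros".*

*Proof.* The product $\Delta(t,\xi)$ converges absolutely and is nonzero for $\operatorname{Re}t>0$. The product $M(t,\xi)=\prod_{i\text{ odd}}L(it+1,C\otimes\xi^i)^{-1}$ has the same properties for $\operatorname{Re}t>\frac12$. This gives the first assertion.

Möbius inversion gives
$$L(t+1,C\otimes\xi)^{-1}=\prod_{i\text{ odd}}M(it,\xi^i)^{\operatorname{Mob}(i)},$$
where $\operatorname{Mob}$ is the Möbius function. On a compact subset of $\operatorname{Re}t>\delta$, all but finitely many factors of this product, and of the product defining $M$, are absolutely convergent Euler products tending to $1$ exponentially in $i$. Both equivalences follow. ∎

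**Remark 5.4.** Condition (b) holds with $\delta=0$ over function fields, by Grothendieck's rationality theorem. It also holds for $N=4$ and $F=\mathbb Q$, by the modularity of elliptic curves [BCDT]. In these cases $E_T$ continues to $\operatorname{Re}s>m$.

In the other direction, suppose that the negative Eisenstein series could be continued to this half-plane as a distribution, as Eisenstein series of reductive groups can. Then the $L$-function of every elliptic or hyperelliptic curve over a number field would continue up to its critical line, with no modularity hypothesis. We do not know how to obtain such a continuation directly.
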